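\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\Sp{\mathbb S}
\def\CP{\mathbb{CP}}
\def\N{\mathbf N}
\def\cR{\mathcal R}
\def\cN{\mathcal N}
\def\eps{\varepsilon}
\def\dd{\mathbf d}
\def\rt{\rho_{\rm top}}

\begin{document}
\title{Classification of ancient Ricci flows coming out of spherical orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\operatorname{SU}(2)$ be finite and nontrivial. We classify the closed ancient Ricci flows whose tangent flow at $-\infty$ is the orbifold $\Sp^4/\Gamma$, under a spin condition on the two halves of the manifold and with no curvature assumption. They correspond bijectively to pairs of hyperk\"ahler ALE spaces attached at the two singular points, modulo the isometries of the orbifold. This turns an existence theorem of Deruelle and Ozuch into a classification. It proves their uniqueness conjecture when $\Gamma$ is $\ZZ_2$, cyclic of odd order, binary tetrahedral or binary icosahedral, and for every $\Gamma$ if the topology of the two halves is prescribed.
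\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main motivations}
By Bamler's theory \cite{Bam1,Bam2,Bam3}, the tangent flows at $-\infty$ of a noncollapsed ancient Ricci flow of dimension $4$ are shrinking solitons with isolated orbifold singularities. One would like to list all the flows having a given tangent flow. For smooth compact tangent flows, see \cite{Li} and the work of Choi and Lai discussed there. We treat the simplest singular case.

Fix a nontrivial finite group $\Gamma\subset\operatorname{SU}(2)$, and let $k$ be the rank of its Dynkin diagram. Let $(M_o,g_o)=\Sp^4/\Gamma$ be the suspension of $\Sp^3/\Gamma$, with curvature $1$ and singular points $p_1,p_2$. Deruelle and Ozuch \cite[Theorem 1.3]{DO} constructed ancient flows with tangent flow $M_o$ by gluing hyperk\"ahler ALE spaces at $p_1$ and $p_2$. Their families have at most $6k$ parameters, and each member is unique within a ball of a weighted function space. They ask whether an orbifold limit forces Ricci-flat ALE bubbles \cite[Question 1.11]{DO}. They conjecture that there are no other ancient flows with the same topology and tangent flow \cite[Conjecture 1.13]{DO}.

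\subsection{Main results}
We say that an ancient Ricci flow on a closed connected $4$-manifold $M$ \emph{comes out of $M_o$} if its Nash entropy is bounded and its tangent flows at $-\infty$ are the shrinking orbifold $M_o$. We write such a flow as a solution of
\begin{equation}\label{flow}
\partial_tg=-2\Ric+\tfrac12\bar R\,g,\qquad t\le T,
\end{equation}
with the volume of $M_o$, where $\bar R$ is the mean scalar curvature. A translation of $t$ amounts to a parabolic rescaling of the original flow.

For $t\ll0$, the equator $\Sp^3/\Gamma$ embeds in $M$ and cuts it into two \emph{caps}, see Section \ref{sec:bam}. The flow has \emph{spin caps} if each cap has an orientation and a spin structure which induce, on the flat cone over its boundary, a spin structure with parallel positive spinors. This holds when the caps are those of \cite{DO}, but it puts no bound on their Betti numbers.

\begin{defn}
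A \emph{bubble} at $p_i$ is a smooth Riemannian $4$-manifold $N_i$ admitting a hyperk\"ahler structure, with an ALE chart at infinity modeled on $T_{p_i}M_o=\RR^4/\Gamma$. Bubbles related by an isometry asymptotic to the identity are identified. A \emph{configuration} is a pair $\N=(N_1,N_2)$ of bubbles. Two configurations are \emph{equivalent} if they differ by an isometry of $M_o$.
\end{defn}

A flow is \emph{asymptotic to $\N$} if, as $t\to-\infty$, it approaches the metric obtained by gluing $N_1$ and $N_2$ to $M_o$ at the length scale $e^t$. The norm is specified in Section \ref{sec:model}.

\begin{theo}\label{main}
Let $\Gamma\subset\operatorname{SU}(2)$ be finite and nontrivial.
\begin{enumerate}
\item Every solution of \eqref{flow} which comes out of $M_o$ and has spin caps is asymptotic to a configuration.
\item Every configuration arises in this way.
\item Two such solutions differ by a time-independent diffeomorphism if and only if their configurations are equivalent.
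\end{enumerate}
Moreover, as $t\to-\infty$, the quantity $e^{2t}\max_M|\Rm|$ has a positive limit, $\Ric$ is bounded, $d_{GH}((M,g(t)),M_o)=O(e^t)$, and $|\mathbf R^+-\operatorname{Id}|=O(e^{4t/3})$ on each cap in its own orientation.
\end{theo}

\begin{coro}\label{cor:count}
Up to isometry and translation of $t$, these flows form a family with exactly $6k-4$ parameters on manifolds homeomorphic to $\#k(\Sp^2\times\Sp^2)$. For $\Gamma=\ZZ_2$ there is also a one-parameter family on $\CP^2\#\CP^2$, indexed by the ratio of the sizes of the two bubbles. No other topology occurs.
\end{coro}

\begin{coro}\label{cor:conj}
A flow on $M$ coming out of $M_o$ has spin caps, and hence is one of the above, in each of the following cases:
\begin{enumerate}
\item $M$ is spin, and $\Gamma$ is $\ZZ_2$, cyclic of odd order, binary tetrahedral or binary icosahedral;
\item $M$ is simply connected, $b_2(M)\le2$ and $\Gamma=\ZZ_2$.
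\end{enumerate}
\end{coro}

Thus \cite[Conjecture 1.13]{DO} holds for these groups, the family being understood to contain all configurations. For the other groups, we prove it only when ``same topology'' refers to the caps. For them, $\#k(\Sp^2\times\Sp^2)$ could induce another spin structure on the equator, and we do not decide whether such flows exist.

\subsection{Related results and discussion of the proof}
The proof has three parts.

We first show that all blow-up limits are hyperk\"ahler. The idea of combining Perelman's entropy with Witten's formula \cite{Wit,Nak} is due to Lopez and Ozuch \cite{LO}, who treat smooth ancient flows assumed to be ALE of order greater than $4/3$. Our limits may be singular, and their decay has to be proved.

We then show that all bubbles have size $e^t$, which excludes bubble trees. The weighted estimates come from blow-up arguments and Liouville theorems, as in \cite{BK,DO}. We apply these to the curvature of $\Lambda^+$ instead of the metric, so that neither a gauge nor an approximate kernel is needed. The law $\dot\zeta=2\mathbf R^+\zeta$ for the periods was found in \cite{DO}, following \cite{Biq}. We derive it for arbitrary solutions from Stokes' theorem.

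Finally, we show that the linearized flow expands $L^2$ norms at most at the rate $e^{2t}$. This uses a Weitzenb\"ock formula known for Einstein metrics and solitons \cite{BR,NO}. Two flows with the same configuration are at $L^2$ distance $o(e^{2t})$, and uniqueness follows. The existence theorem of \cite{DO} is not used.

\subsection{Organization of the article}
Sections \ref{sec:prel} and \ref{sec:liou} contain preliminaries and Liouville theorems. Section \ref{sec:spin} identifies the blow-up limits. Section \ref{sec:weight} proves the weighted estimates, which are applied to ancient flows in Section \ref{sec:size} and to initial value problems in Section \ref{sec:forward}. Section \ref{sec:uniq} concludes.

\section{Preliminaries and notations}\label{sec:prel}

We write $a\simeq b$ if $a/b$ is bounded above and below by positive constants.

\subsection{Curvature in dimension $4$}
The operator $\Rm$ on $2$-forms is the identity on the unit sphere. Let $E$ be the traceless Ricci tensor and $\kappa=\bar R/12$. On an oriented region, take an orthogonal frame $\omega=(\omega_i)$ of $\Lambda^+$ with $|\omega_i|^2=2$, and write
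\[
F_i=\Rm(\omega_i)=\textstyle\sum_jA_{ij}\omega_j+B_i,\qquad B_i\in\Lambda^-.
\]
We regard $\omega,F,B$ as $\Lambda^+$-valued $2$-forms. The symmetric matrix $A$ is $\mathbf R^+$. Up to constant factors, $F$ is the curvature of $\Lambda^+$, and $B$ is $E$ under $\operatorname{Sym}^2_0=\Lambda^-\otimes\Lambda^+$. Set
\[
\alpha=A-\kappa\operatorname{Id},\qquad G=F-\kappa\omega,\qquad P=\Rm-\kappa\operatorname{Id}.
\]
We identify the bundles at different times by Uhlenbeck's trick, and denote the resulting time derivative by $D_t$. The connection of $\Lambda^+$ then follows the Yang--Mills flow. Its speed is a multiple of $|d_\nabla^*F|=2|d_\nabla^*B|\le C|\nabla A|$. As $2$-forms with values in a fixed bundle,
\begin{equation}\label{evol}
d_\nabla F=d_\nabla\omega=0,\qquad \partial_tF=-d_\nabla d_\nabla^*F,\qquad \partial_t\omega=-2B-\tfrac12(R-\bar R)\omega.
\end{equation}
When $\kappa$ is bounded, Hamilton's equation for $A$ and the identity $\frac d{dt}\int R=\int(2|E|^2-\frac12(R-\bar R)^2)$ give
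\begin{equation}\label{alpha}
|(D_t-\Delta)\alpha|\le C(|G|+|G|^2+|\kappa'|),\qquad |\kappa'|\le C\|G\|_{L^2}^2.
\end{equation}

For a symmetric tensor $h$, put $\Rm(h)_{ij}=R_{ikjl}h_{kl}$, so that $\Rm(g)=\Ric$. For traceless $\phi$, let $\mathcal L\phi$ be the traceless part of $\Delta\phi+2\Rm(\phi)$.

\begin{lemma}\label{weitz}
For every metric, $\mathcal L\phi=-2d_\nabla^-d_\nabla^*\phi+2\phi A$, where $A$ acts on the factor $\Lambda^+$. Along \eqref{flow}, $D_tB=\mathcal LB+\frac12(R-\bar R)B$.
\end{lemma}
\begin{proof}
The second formula is the evolution equation of $E$. By the decomposition of the curvature and the Weitzenb\"ock formula for $2$-forms, both sides of the first one equal $\Delta\phi+2W^-\phi+2\phi W^+-\frac R6\phi$ plus a multiple of $B\#\phi$. Here $\#$ is the unique invariant product on $\Lambda^-\otimes\Lambda^+$. The anti-selfdual part of \eqref{evol} reads $D_tB=-2d_\nabla^-d_\nabla^*B+2BA+\frac12(R-\bar R)B$. So the two sides agree for $\phi=B$, and the multiples are equal.
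\end{proof}

\begin{lemma}[Frames and periods]\label{frame}
Let $K$ be a compact, simply connected, oriented $4$-manifold with boundary carrying a solution of \eqref{flow}. Assume that $s^{-2}g(t)$ is uniformly equivalent to a fixed metric and that $s^2\sup|F|$ is small. A time-independent frame of $\Lambda^+$ at a base point extends to a frame on $K$ in which
\begin{equation}\label{exact}
F_i=da_i+O(s^2\sup|F|^2).
\end{equation}
The period $\zeta=(\int_\Sigma\omega_i)_i\in\RR^3$ of a fixed $2$-cycle $\Sigma$ satisfies
\begin{equation}\label{period}
|\dot\zeta-2\kappa\zeta|\le Cs^2\sup_K\big(|\alpha|+s|\nabla A|+s^2|F|^2\big).
\end{equation}
Replacing $\Sigma$ by a homologous cycle, or $K$ by a larger such domain with the base frame moved by parallel transport, changes $\zeta$ by $O(s^4\sup|F|)$.
\end{lemma}
\begin{proof}
Cover $K$ by finitely many contractible sets, each with a fixed smooth family of paths from the base point, and transport the frame along them. As $K$ is simply connected, the local frames differ by $O(s^2\sup|F|)$. Average them with a partition of unity and orthonormalize. The result satisfies $|\nabla\omega_i|\le Cs\sup|F|$ and $|D_t\omega_i|\le Cs\sup|\nabla A|$. The first bound gives \eqref{exact}, with $a$ a multiple of the connection form. By Stokes' theorem it also gives the last assertion. Integrating \eqref{exact} yields $\int_\Sigma B_i=-\sum_j\int_\Sigma A_{ij}\omega_j+O(s^4\sup|F|^2)$. Insert this in the last equation of \eqref{evol}.
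\end{proof}

In our applications, $(K,s^{-2}g)$ ranges in a precompact family and the cycles have mass $O(s^2)$, so the constants are uniform.

\subsection{ALE spaces and model metrics}\label{sec:model}
Let $X$ be a Ricci-flat ALE orbifold. By the Bishop--Gromov inequality and the splitting theorem, applied to $X$ and its covers, $\pi_1(X^{\rm reg})$ is finite and is generated by the fundamental group of the unique end. Unless $X$ is a flat cone, its local groups have smaller order than its group at infinity.

We use the following results of Kronheimer \cite{Kr1,Kr2}. A bubble $N$ is diffeomorphic to the minimal resolution of $\mathbb C^2/\Gamma$, and has charts of order $4$. Its K\"ahler forms, normalized to be asymptotic to a standard triple on $\RR^4$, define \emph{periods} $\zeta:H_2(N;\ZZ)\to\RR^3$. Only for $\Gamma=\ZZ_2$ can this triple have either duality. The periods which occur are exactly those which vanish on no \emph{root}, that is, on no class of square $-2$. Each root is represented by a connected curve of area $|\zeta|$, holomorphic for one of the complex structures. The periods determine the hyperk\"ahler manifold. Hence \emph{only finitely many bubbles have given periods}. Indeed, the charts compatible with the triple differ by the normalizer of $\Gamma$ in $\operatorname{SU}(2)$, whose identity component acts isometrically on $N$.

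Let $r$ be the distance to $\{p_1,p_2\}$ in $M_o$, and let $\mathbf e$ be the Euclidean metric in normal coordinates $x$ at $p_i$. Given $\N$, attach $N_i$ to $M_o$ by a chart of order $4$ dilated by $\eps$. On the resulting manifold $M_\N$, define $\gamma_\eps=\gamma_\eps(\N)$ as $\eps^2g_{N_i}$ inside $\{r=L\eps\}$, and outside as
\[
\mathbf e+\chi_1(\eps^2g_{N_i}-\mathbf e)+\chi_2(g_o-\mathbf e).
\]
Here $L$ is a large constant, $\chi_1$ decreases from $1$ to $0$ for $r\in[\frac12,1]$, and $\chi_2$ increases from $0$ to $1$ for $r\in[L\eps,2L\eps]$. Extend $r$ by $L\eps$ inside. Since $F=0$ on $N_i$ and $F=\omega$ on $M_o$,
\begin{equation}\label{model}
|F-\omega|+r^2|\Rm-\operatorname{Id}|\le C(\eps/r)^4
\end{equation}
on each half of $M_\N$, with the corresponding bounds on derivatives. With respect to $\gamma_\eps$, put
\[
\|h\|_{l,b}=\sup\sum_{i\le l}(r/\eps)^br^i|\nabla^ih|,\qquad \dd_\eps(g,\N)=\inf_{\varphi}\|\varphi^*g-\gamma_\eps\|_{2,1/2},
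\]
where $\varphi$ ranges over diffeomorphisms. A flow is \emph{asymptotic to $\N$} if $\dd_{e^t}(g(t),\N)\to0$ as $t\to-\infty$.

A sequence $(M,g_j)$ has \emph{profile $\N$ of order $b$} at scales $\eps_j\to0$ if two conditions hold. First, there are embeddings $\Phi_j:\{r\ge L\eps_j\}\to M$ with $r^i|\nabla^i(\Phi_j^*g_j-g_o)|\le C(\eps_j/r)^b$. Second, near each pole, $\eps_j^{-2}g_j$ converges to the bubble, and $x\mapsto\Phi_j(\eps_jx)$ converges to one of its charts.

\begin{lemma}\label{ident}
(a) If $g_j$ has profile $\N$ of order $b\le4$, with $l+2$ derivatives, and $0<b'<b$, then $\|\varphi_j^*g_j-\gamma_{\eps_j}\|_{l,b'}\to0$ for suitable diffeomorphisms $\varphi_j$.

(b) If $\N'$ is equivalent to $\N$, then $\dd_\eps(\gamma_\eps(\N'),\N)\to0$ as $\eps\to0$. Otherwise its lower limit is positive.
\end{lemma}
\begin{proof}
(a) Let $\Theta$ be the transition from the limit chart to that of the model. The transformation law of the Christoffel symbols gives $\partial^2\Theta=O(|x|^{-1-b})$. Hence $\Theta(x)=x+v+O(|x|^{1-b''})$ for $b'<b''<b$, and we can take $v=0$ by $\Gamma$-equivariance. Interpolate between $\Theta$ and the identity at a radius $L_j\to\infty$ growing slowly. Inside this radius, use the convergence to $N_i$. Outside, both metrics differ from $g_o$ by $O((\eps_j/r)^{b''})=o((\eps_j/r)^{b'})$.

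(b) The first claim follows from (a). If the lower limit is $0$, almost optimal diffeomorphisms $\varphi_j$ subconverge to an isometry of $M_o$ and, after rescaling, to isometries of the bubbles. On $\{L'\eps_j\le r\le1/L'\}$ we have $|\partial^2\varphi_j|\le C(\eps_j^{1/2}r^{-3/2}+r)$, so $\partial\varphi_j$ oscillates by $O(L'^{-1/2})$. Letting $L'\to\infty$, the isometries of the bubbles are asymptotic to the differential of the isometry of $M_o$.
\end{proof}

\subsection{Noncollapsed ancient flows}\label{sec:bam}
Let $\rho(x,t)$ be the largest $s$ with $|\Rm|\le s^{-2}$ on $B_t(x,s)$. A \emph{blow-up} at points $(x_j,t_j)$ is a subsequential limit of the flows parabolically rescaled so that $\rho(x_j,t_j)=1$. Its \emph{slice limit} is the connected, possibly incomplete, pointed smooth limit of the slices $t=t_j$, taken over the regions where the rescaled $\rho$ stays positive.

We use the following facts on a closed, unnormalized ancient flow with bounded Nash entropy $\cN$. The conjugate heat kernel measures are denoted by $\nu$.

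\smallskip\noindent\textbf{(B1)} One has $R\ge0$ and $\Vol B(x,s)\le Cs^4$. The measure $\nu_{x,t;t-\tau}$ has density at most $C\tau^{-2}$ and variance at most $C\tau$. The function $\cN_{x,t}(\tau)$ is nonincreasing in $\tau$ and $C\tau^{-1/2}$-Lipschitz in $x$ \cite{Bam1}. The Sobolev inequality $\|u\|_{L^4}^2\le C\int(4|\nabla u|^2+Ru^2)$ holds \cite{CMZ}, and $\pi_1(M)$ is finite \cite{Bam4}. By forward and backward pseudolocality \cite{Per,Bam3}, the flow has bounded geometry at scale $\rho$ on a parabolic ball of radius $c\rho$.

\smallskip\noindent\textbf{(B2)} \cite{Bam2}, \cite[Section 2]{Bam3}. Blow-ups exist as $\mathbb F$-limits. The regular part $\cR$ is a Ricci flow spacetime over $(-\infty,0)$, on which the convergence is smooth. Both $\rho$ and $\cN$ pass to the limit. Each slice $\cR_t$ is connected and has full measure, so it is the slice limit through any of its points. By compactness, the last property gives $\nu_{x,t;t-\tau}\{\rho\ge c\sqrt\tau\}\ge\frac12$. Hence $\sup_{\cR_t}\rho\to\infty$ as $t\to-\infty$.

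\smallskip\noindent\textbf{(B3)} If $\rho^2R\to0$ at the base points, the blow-up is a static Ricci-flat ALE orbifold $X$, with slice limit $X^{\rm reg}$. Indeed, $2\iint|\Ric|^2d\nu\,dt$ is at most the value of $R$ at the base point. So the limit is static, and its tangent cones, including at infinity, are of the form $\RR^4/\Gamma'$ \cite[Section 2]{Bam3}. The Gauss--Bonnet formula on annuli gives finite energy, and \cite{BKN} applies.

\smallskip
Suppose that the flow comes out of $M_o$. Its blow-downs converge smoothly on domains $U_j\subset M$ which exhaust $M_o^{\rm reg}$. Since $b_1(M)=0$, the equator separates $M$. This defines the caps. We transport their orientations and spin structures in time by isotopy.

\begin{lemma}\label{hidden}
At time $-1$ of the blow-downs, $\Vol(M\setminus U_j)\to0$. Consequently $\rho\to0$ uniformly on $M\setminus U_j$.
\end{lemma}
\begin{proof}
Let $v(z,t)=\nu_{z,t;-3}(U_j)$, a solution of the heat equation. As the regular part has full measure, $v\to1$ on it. By the gradient estimate \cite[Theorem 4.1]{Bam1}, $v(\cdot,-2)\to1$ uniformly at bounded distance from $U_j$. We have $\frac d{dt}\int v=-\int Rv$ and $R\ge0$. Comparing with the volume of the shrinking orbifold gives $\int_{M\setminus U_j}v\to0$ at the times $-2$ and $-1$.

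Suppose $v(z_j,-1)\ge\frac12$. The reproduction formula and the density bound give $\nu_{z_j,-1;-2}(U_j)\ge\frac13$. By the variance bound, all but an arbitrarily small part of this measure lies at bounded distance from $U_j$. Hence $v(z_j,-1)\to1$. Since $M$ is connected, $v(\cdot,-1)\to1$ uniformly, which proves the first claim. The second follows from noncollapsing.
\end{proof}

\section{Liouville theorems}\label{sec:liou}

\subsection{Removable singularities}

\begin{lemma}\label{remov}
On a punctured ball in a smooth Riemannian $4$-manifold, let $G$ be a $\Lambda^+$-valued $2$-form with symmetric selfdual part and $d_\nabla G=0$. If $|G|+|\Delta G|=O(r^{-7/2})$, then $G=O(r^{-3/2})$.
\end{lemma}
\begin{proof}
In normal coordinates and radial gauge, weighted elliptic theory gives $G=r^{-4}S_1(x)+r^{-2}S_0+O(r^{-3/2})$, with one derivative. Here $S_0$ is constant and $S_1$ is linear. Since $d_\nabla G=0$, both leading terms are closed. For the second one this means $x\wedge S_0=0$ for all $x$, so $S_0=0$. For the first it means $r^2dS_1=4x\wedge S_1$. Wedging with $x$ gives $dS_1=0$. Hence $x\wedge S_1=0$, and the components of $S_1$ are $x\wedge v_i$ with $v_i$ constant. The symmetry reads $J_jv_i=J_iv_j$, where the $J_i$ are the standard complex structures. Thus $v_2=-J_3v_1$ and $v_3=J_2v_1$. Then $J_3v_2=J_2v_3$ gives $v_1=-v_1$, so all $v_i$ vanish.
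\end{proof}

Suppose now that such a form $G(t)=O(r^{-7/2})$ satisfies $\partial_tG=-d_\nabla d_\nabla^*G+O(r^{-7/2})$ on a static background. The lemma applies to its mollifications in time, which are therefore $o(r^{-2})$. So any linear heat equation with smooth static coefficients satisfied by a component of $G$ holds across the puncture.

\subsection{On hyperk\"ahler ALE orbifolds}

\begin{prop}\label{liouALE}
Let $X$ be a hyperk\"ahler ALE orbifold, possibly flat.

(a) An exact anti-selfdual form on $X$ which tends to $0$ at infinity vanishes. If the three K\"ahler forms are exact, then $X$ is flat.

(b) Remove from $X$ a finite set containing its singular points. Let $\rho>0$ be comparable to the distance to this set near it, and to the radius at infinity. Let $G(t)$ be a triple of exact $2$-forms with symmetric selfdual part, such that $\partial_tG=-dd^*G$ and $|G|\le C(\rho^{-7/2}+\rho^{-1/2})$. If $G$ is ancient or has initial value $0$, then $G=0$.
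\end{prop}
\begin{proof}
(a) Such a form $\beta$ is harmonic, so $\beta=r^{-2}S_0+o(r^{-2})$ at infinity. Closedness gives $S_0=0$. On large spheres, $\beta$ has a primitive of size $o(r^{-1})$, and the boundary term in Stokes' formula does not depend on the primitive. Thus $\int|\beta|^2=-\int\beta\wedge\beta=0$.

Next, solve $\Delta u=4$ with $\nabla^2u-g\to0$ at infinity. The forms $\frac12d(\iota_{\nabla u}\omega_i)-\omega_i$ are anti-selfdual, and they are the components of $\nabla^2u-g$. If they are exact, then $\nabla^2u=g$, so $X$ is a flat cone.

(b) By Lemma \ref{remov}, $G$ is smooth on the orbifold. The functions $\langle G_i,\omega_j\rangle$ solve the scalar heat equation and are bounded in $L^1+L^9$. They vanish by the heat kernel bound $C\tau^{-2}$ in the ancient case, and by uniqueness in the other. Now apply (a).
\end{proof}

\subsection{On spaces of constant curvature}

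\begin{prop}\label{liouW}
Let $W$ be a selfdual or anti-selfdual Weyl-type tensor with $d_\nabla W=0$, on the regular part of $M_o$ or of a flat cone. Assume $W=O(r^{-5})$ at the singular points and, on the cone, $W\to0$ at infinity. Then $W=0$.
\end{prop}
\begin{proof}
If the curvature is $c\in\{0,1\}$, then $\Delta W=6cW$. The refined Kato inequality \cite{CGH} gives $\Delta|W|^{1/3}\ge2c|W|^{1/3}$. This holds across the singular points because $|W|^{1/3}=o(r^{-2})$. Apply the maximum principle.
\end{proof}

\section{The blow-up limits are hyperk\"ahler}\label{sec:spin}

Let $\hat g(\hat t)$ be an unnormalized flow coming out of $M_o$, with spin caps. In this section only, we use the normalization $g=\hat g/(6|\hat t|)$, $t=-\frac16\log|\hat t|$. By Lemma \ref{hidden}, $g$ differs from the metric in \eqref{flow} by a factor tending to $1$. The form $F$ is computed in the orientation of the cap. Blow-ups are taken at times tending to $-\infty$ and at points where $\rho\to0$. Let $\rt(x,t)$ be the infimum of the radii $s$ such that $B_t(x,s)$ contains a $2$-cycle of nonzero self-intersection.

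\begin{theo}\label{hk}
Every blow-up is a static hyperk\"ahler ALE orbifold. For $t\ll0$, one has $|F|\le C\rho^{-1/2}$ and $\rho\simeq\rt$.
\end{theo}

\subsection{Decay and necks}
For $\eta>0$, let
\[
\sigma(T)=\sup\{\rho(x,t):\ t\le T,\ \rho^2|F-\omega|(x,t)\ge\eta\},\qquad\sup\emptyset=0.
\]
By Lemma \ref{hidden}, $\sigma(T)\to0$ as $T\to-\infty$. We will show that $\sigma(T)=0$ for $T\ll0$.

\begin{lemma}\label{gap}
There are $\eta$ and $C$ such that $|F|\le C(\sigma(T)^{3/2}\rho^{-7/2}+\rho^{-1/2})$ for $t\le T\ll0$.
\end{lemma}
\begin{proof}
Add $\theta\rho^{-2}$ to the weight, so that the best constant is finite, and let us bound it independently of $\theta>0$. If this fails, the best constants tend to infinity along some $\eta_j\to0$, $T_j\to-\infty$ and $\theta_j$. Choose points where they are attained up to a factor $2$. Since $\rho^2|F|\le C$, we have $\rho\to0$ and $\sigma(T_j)/\rho\to0$ there. By the definition of $\sigma$ and (B3), the blow-up is an ALE orbifold with $F=0$. The universal cover of its regular part is finite and hyperk\"ahler.

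Divide $F$ by its norm at the base point. By \eqref{evol} and interior estimates, it converges to a nonzero ancient solution of $\partial_tG=-dd^*G$, bounded by $C(\rho^{-7/2}+\rho^{-1/2})$. On the cover, this solution is exact by \eqref{exact}. This contradicts Proposition \ref{liouALE}.
\end{proof}

Fix this $\eta$. By the lemma and (B3), a blow-up at times $t_j\le T_j\to-\infty$ with $\rho/\sigma(T_j)\to\infty$ is an ALE orbifold with flat positive spinor bundle. We call such blow-ups \emph{outer}.

\begin{lemma}\label{neck}
There is $L$ with the following property. Let $t_j\le T_j\to-\infty$ and $L\sigma(T_j)\le\lambda_j:=\rho(y_j,t_j)\to0$. After passing to a subsequence, let $Y$ be the slice limit at $(y_j,t_j)$. Then:
\begin{enumerate}
\item $Y$ has an ALE end with some group $\Gamma'$, on which $h=g-\mathbf e$ satisfies $|h|+|x||\partial h|\le C|x|^{-b}$ for some $b>1$. Its asymptotic cone has a parallel positive spinor.
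\item In $M$, each large coordinate sphere bounds on its inner side a domain contained in a cap.
\item In the rescaled flows, $\liminf\cN_{z_j}(S)\ge-\log|\Gamma'|$ for all $S>0$ and all $z_j$ at bounded distance from $y_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Going up.} The function $\rho$ is unbounded on every outer blow-up. By compactness, there is $L$ such that, for $t\le T\ll0$, any point $y$ with $L\sigma(T)\le\rho(y)\le1/L$ can be joined to a point with $\rho=2\rho(y)$ by a path of length at most $L\rho(y)$ in $\{\rho\ge\rho(y)/L\}$. Iterating gives uniformly Lipschitz paths $c_j:[\lambda_j,1/L]\to(M,g(t_j))$ with $c_j(\lambda_j)=y_j$ and $\rho(c_j(s))\simeq s$.

\emph{Going down.} Fix a small $\theta>0$. Call $s$ a \emph{neck scale} if, around $c_j(s)$, the pair $(s^{-2}g,\rho/s)$ is $\theta$-close to $(\mathbf e,|x|)$ on $\{\theta<|x|<1/\theta\}\subset\RR^4/\Gamma'$. Its \emph{type} is the cone with its induced spin structure. Noncollapsing allows only finitely many types, and the type is constant along an interval of neck scales. Call a type \emph{good} if it has a parallel positive spinor.

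If $s_j\to0$ slowly, then $s_j$ is a neck scale of good type, by the hypothesis on the caps. Let $s_j'$ be the lower end of the interval of neck scales containing $s_j$. Suppose $s_j'/\lambda_j\to\infty$. The blow-up $X$ at $c_j(s_j')$ is outer, and the limit path runs from a singular point $p$ to infinity. It is not a flat cone, since the interval could then be extended. Its end has good type and generates $\pi_1(X^{\rm reg})$. So $X$ has a parallel positive spinor. The cone at $p$ is therefore good, and its group is strictly smaller. We restart from scales $\lambda_j\ll s_j\ll s_j'$ which see this cone.

After finitely many steps, all scales in some interval $[C\lambda_j,s_j]$ with $s_j/\lambda_j\to\infty$ are neck scales of a single good type $\RR^4/\Gamma'$. They form an end of $Y$. An outer blow-up at these scales has the same group at a singular point and at infinity, so it is the flat cone. Hence $\rho^2|\Rm|\to0$ along this end.

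\emph{Decay.} On $Y$, Lemma \ref{gap} and interior estimates give $|F|+\rho|\nabla F|\le C\rho^{-7/2}$. We claim that $|\Rm|\le C(\rho^{-13/4}+\theta'\rho^{-2})$ on the end, with $C$ independent of $\theta'>0$. Otherwise, almost extremal points tend to infinity. Rescale at them and normalize $\Rm$. The components $F$ disappear in the limit. The Bianchi identity, which is elliptic for $W^-$, gives convergence to a nonzero tensor excluded by Proposition \ref{liouW}. Thus $|\Rm|\le C\rho^{-13/4}$. By \cite[Theorem 1.1]{BKN}, an end with this curvature decay and Euclidean volume growth has $C^1$ coordinates of every order $b<5/4$. This proves (1).

A coordinate sphere separates $M$ because $b_1(M)=0$. The path $c_j$ joins its outer side to the spherical region. This proves (2).

The Nash entropy of $\RR^4/\Gamma'$ is at least $-\log|\Gamma'|$ at all points and scales. Take scales $s\gg\lambda_j$ at which the blow-up is this cone. By (B1) and (B2), for any $a>0$,
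\[
\cN_{z_j}(S\lambda_j^2)\ge\cN_{z_j}(as^2)\ge\cN_{c_j(s)}(as^2)-Ca^{-1/2}\ge-\log|\Gamma'|-Ca^{-1/2}-o(1).
\]
Letting $a\to\infty$ proves (3).
\end{proof}

\subsection{Entropy and Witten's formula}
The next lemma adapts the strategy of \cite{LO}. It uses no regularity of the limit behind the neck.

\begin{lemma}\label{witten}
In the situation of Lemma \ref{neck}, $Y$ has a nonzero parallel positive spinor.
\end{lemma}
\begin{proof}
We work with the unnormalized flows, rescaled so that $\lambda_j=1$.

\emph{Step 1: a sharp logarithmic Sobolev inequality} (compare \cite{CMZ}). Fix $\tau>0$ and put $Z_0=(4\pi\tau)^2/|\Gamma'|$. Let $u=u_j$ be supported at bounded distance from $y_j$, with $Z=\int u^2$ bounded. We claim that, as $j\to\infty$,
\begin{equation}\label{lsi}
\tau\int(4|\nabla u|^2+Ru^2)-\int u^2\log u^2+Z\log(Z/Z_0)-4Z\ge-o(1).
\end{equation}
Let $v_s$ be the conjugate heat flow of $u^2/Z$ after backward time $s$, and let
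\[
n(s)=-\int v_s\log v_s-2\log(4\pi(\tau+s))-2.
\]
The derivative of $(\tau+s)n(s)$ is Perelman's $\mathcal W(s)\le\mathcal W(0)$. So $S\,\mathcal W(0)\ge(\tau+S)n(S)-\tau n(0)$. By concavity, $n(S)\ge\inf_{z\in\operatorname{supp}u}\cN_z(S)-2\log(1+\tau/S)$. Also, $n(0)$ is bounded above because the support has bounded volume. Let $j\to\infty$, and then $S\to\infty$. We get $\liminf\mathcal W(0)\ge-\log|\Gamma'|$, which is \eqref{lsi}.

\emph{Step 2: a harmonic spinor.} Make the metric exactly round near the equator and double the cap. This gives a closed spin manifold with $R\ge0$, $R\not\equiv0$. By a partition of unity, it satisfies the Sobolev inequality of (B1) with a uniform constant. Its Dirac operator $D$ is invertible.

Let $\psi_0$ be a positive spinor supported in the end of $Y$, constant and of norm $1$ for $|x|\ge L_0$. Then $\nabla\psi_0\in L^2$ because $b>1$. Solve $D\xi_j=-\mathbf 1_{\{|x|\le L_j\}}D\psi_0$, where $L_j\to\infty$ slowly. The Lichnerowicz formula bounds $\|\nabla\xi_j\|_{L^2}$ and $\|\xi_j\|_{L^4}$. The spinor $\psi_j=\psi_0+\xi_j$ is harmonic on the whole inner side of $\{|x|=L_j\}$. It subconverges on $Y$ to a harmonic spinor $\psi=\psi_0+\xi$ with $\xi\in L^4$ and $\nabla\xi\in L^2$. In particular $\psi\neq0$.

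\emph{Step 3: the test function.} Let $f=|x|^2/4\tau$ for $|x|\ge L_0$, extended by a constant inside. On the inner side, let $\chi$ be a logarithmic cutoff in $d(y_j,\cdot)$ between $\Lambda$ and $\Lambda^2$. Let $\chi=1$ on the end. The volume bound gives $\|\nabla\chi\|_{L^4}^2\le C(\log\Lambda)^{-3/2}$. Take $u=\chi e^{-f/2}|\psi_j|$, cut off so far out in the end that the resulting error is negligible. The Lichnerowicz formula for $\chi e^{-f/2}\psi_j$ and the refined Kato inequality $|\nabla|\psi_j||^2\le\frac34|\nabla\psi_j|^2$ give
\[
\int(4|\nabla u|^2+Ru^2)\le4\int|\nabla(\chi e^{-f/2})|^2|\psi_j|^2-\int\chi^2e^{-f}|\nabla\psi_j|^2.
\]
The inner side contributes at most $C(\Lambda)$ to $Z$ and to $-\int u^2\log u^2$.

We let $j\to\infty$, then $\tau\to\infty$, then $\Lambda\to\infty$. From now on, integrals without a domain are over $\{|x|\ge L_0\}$. Since $h,\xi\in L^4$, we have $\int(1+f)e^{-f}(|h|^2+|\xi|^2)=o(\tau)$. Hence $Z-Z_0=o(\tau^{3/2})$ and $Z\log(Z/Z_0)\le Z-Z_0+o(\tau)$. For compact $K\subset Y$ and large $\Lambda$, \eqref{lsi} now gives
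\begin{equation}\label{key}
\tau\int_Ke^{-f}|\nabla\psi|^2\le I_\tau+C\tau(\log\Lambda)^{-3/2}+o(\tau),
\end{equation}
where
\[
I_\tau=\int\big(\tau|\nabla f|^2+f-3-\log|\psi|^2\big)|\psi|^2e^{-f}dv_g-Z_0.
\]

\emph{Step 4: $I_\tau\le o(\tau)$.} Put $q=|\psi|^2-1$, use $(1+q)\log(1+q)\ge q$, and expand in $h$. The quadratic terms are $o(\tau)$, and $\int_{\RR^4/\Gamma'}(2f-3)e^{-f}dx=Z_0$. Therefore
\begin{align*}
I_\tau&\le\int\Big(-\tau h(\partial f,\partial f)+\tfrac12(2f-3)\tr h+(2f-4)q\Big)e^{-f}dx+o(\tau)\\
&=\tau\int\big(\partial_mh_{im}-\partial_ih_{mm}-2\partial_i|\psi|^2\big)\,\partial_ie^{-f}dx+o(\tau).
\end{align*}
For the equality, integrate by parts and use $\partial_i\partial_me^{-f}=(\partial_if\,\partial_mf-\delta_{im}/2\tau)e^{-f}$. Since $D\psi=0$, Witten's computation \cite{Wit} of $4\operatorname{Re}\langle\psi,\nabla_i\psi+e_i\cdot D\psi\rangle$ gives
\[
2\partial_i|\psi|^2=\partial_mh_{im}-\partial_ih_{mm}+2\operatorname{Re}\langle\psi_0,[e_i,e_m]\cdot\partial_m\xi\rangle+\mathcal E_i.
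\]
The remainder $\mathcal E$ is bounded by $C(|h|+|\xi|)(|\partial h|+|\partial\xi|)+C|\xi|^2|\partial h|$, so it lies in $L^{4/3}$. The commutator term is divergence free, and $\partial e^{-f}\rightharpoonup0$ in $L^4$. Hence $I_\tau\le o(\tau)$, and \eqref{key} gives $\nabla\psi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{hk}}
Suppose that $\sigma(T_j)>0$ with $T_j\to-\infty$. Blow up at points with $t_j\le T_j$, $\rho\ge\sigma(T_j)/2$ and $\rho^2|F-\omega|\ge\eta$. Let $J$ be the set of $t<0$ such that $\rho$ is unbounded on $\cR_t$. By Lemmas \ref{neck} and \ref{witten}, a slice containing a point with $\rho>2L$ belongs to $J$ and has $F=0$. So $J$ is open, and it is nonempty by (B2). If $t<0$ is in the closure of $J$, then $F=0$ on $\cR_t$ by continuity. Thus $R=0$ there, and $t\in J$ by (B3). We conclude that $F=0$ on $\cR$. This contradicts the choice of the base points, near which the geometry is bounded.

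Hence $\sigma(T)=0$ for $T\ll0$. Lemma \ref{gap} gives $|F|\le C\rho^{-1/2}$, and (B3) and Lemma \ref{witten} identify the blow-ups.

Balls of radius $c\rho$ are contractible, so $\rt\ge c\rho$. Suppose that $\rt/\rho\to\infty$ at $(x_j,t_j)$, with $t_j\to-\infty$. Moving towards a pole if necessary, we may assume $\rho(x_j)\to0$. Point picking gives $y_j$ with $d(x_j,y_j)=o(\rt(x_j))$ and $\rho(y_j)\le\rho(x_j)$, at which the blow-up satisfies $\rho\ge\frac12$. This blow-up is a smooth nonflat hyperk\"ahler ALE space, so it contains a root. This is a contradiction.\qed

\section{Weighted curvature estimates}\label{sec:weight}

We return to \eqref{flow}. Consider a sequence of solutions on a fixed manifold, on time intervals whose upper ends tend to $-\infty$, together with positive nondecreasing functions $\eps(t)$ tending uniformly to $0$. Assume:

\smallskip\noindent\textbf{(H1)} $\rho\simeq\rt$ and $\Vol B(x,s)\le Cs^4$.

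\noindent\textbf{(H2)} At points where $\rho$ stays away from $0$, the flows subconverge to the static $M_o^{\rm reg}$. At points where $\rho\to0$, the rescaled flows subconverge to the regular part of a static hyperk\"ahler ALE orbifold, which is a flat cone if $\rho/\eps\to\infty$. The convergence is backward in time, as far as the flows are defined.

\smallskip
Disjoint cycles of nonzero self-intersection are independent in homology. So (H1) implies:
\begin{equation}\label{cover}
\{\rho\le s\}\text{ is covered by $b_2(M)$ balls of radius $Cs$, and has volume at most }Cs^4.
\end{equation}
In particular $\kappa\to1$. We use the weight
\[
w=\min\{(\eps/\rho)^3,(\eps/\rho)^{1/2}\}+\ell
\]
in two situations.

In the \emph{ancient case}, $|F|\le C\rho^{-1/2}$, and $\ell=\theta\rho^{-1/2}$ with an arbitrary $\theta\in(0,1]$.

In the \emph{initial value case}, the flow starts at a time $t_0$, $\eps=e^t$, $\eps_0=e^{t_0}$, $\rho\ge c\eps$, and
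\[
\ell=\eta\,\eps_0\,\rho^{-1/2}(\rho^2+t-t_0)^{-5/4}
\]
for some $\eta\in[0,1]$. In this case we assume $\rho^l|\nabla^lG|+\rho^{2+l}|\nabla^lP|\le Cw$ at time $t_0$, for $l\le8$. Note that $\ell\le C(\eps/\rho)^{1/2}\bar\ell(t)$, where
\[
\bar\ell(t)=\eta\,\eps_0^{1/2}(\eps_0^2+t-t_0)^{-5/4},\qquad\int_{t_0}^\infty\bar\ell=4\eta.
\]

\begin{prop}\label{weighted}
In both cases, $Q=\sup(|G|+\rho^2|P|)/w$ is bounded along the sequence. Moreover $\rho^l|\nabla^lG|\le C_lw$, for all $l$ in the ancient case and for $l\le6$ in the initial value case.
\end{prop}
\begin{proof}
Each $Q$ is finite. Test the evolution equation of $R$ against a cutoff function near the equator. This shows that $\kappa$ oscillates by at most $CQ\,w|_{\rho=1}$ over a unit time interval. By \eqref{evol}, for fixed $t_*$ the form $G'=F-\kappa(t_*)\omega$ solves $\partial_tG'=-d_\nabla d_\nabla^*G'-\kappa(t_*)\partial_t\omega$, and $\partial_t\omega$ is linear in $G$. Parabolic estimates therefore give $\rho^l|\nabla^lG|\le C_lQw$. The Bianchi identity then controls the derivatives of $W^-$. It remains to bound $Q$.

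Suppose $Q_j\to\infty$. Choose $(x_j,t_j)$ where $c_j=|G|+\rho^2|P|\ge Q_jw/2$. Put $\rho_j=\rho(x_j,t_j)$ and $t_*=t_j$. After rescaling by $\rho_j$, the limit of $w/w(x_j,t_j)$ at earlier times is at most $C(\rho^{-3}+\rho^{-1/2})$. Limits of $G/c_j$ are ancient or have initial value $0$.

\emph{Case 1: $\rho_j\not\to0$.} On $M_o^{\rm reg}$, the limit of $G'/c_j$ is $O(r^{-3})$, and that of $P/c_j$ at time $t_j$ is $O(r^{-5})$. The limit of $E/c_j$ solves $\partial_tE=\Delta E-2E$, across the poles by Lemma \ref{remov}. It is bounded in $L^1$, so it vanishes. By the Bianchi identity, the limit of $(R-\bar R)/c_j$ is constant. It has mean $0$ by \eqref{cover}. So the limit of $P/c_j$ is a closed Weyl-type tensor, and it vanishes by Proposition \ref{liouW}. This contradicts the choice of $x_j$.

\emph{Case 2: $\rho_j\to0$ and $|G|(x_j,t_j)\ge c_j/2$.} The oscillation of $\kappa$ is $O(\rho_j^{1/2}c_j)$. So $G/c_j$ converges to a nonzero closed solution of $\partial_tG=-dd^*G$ on the blow-up $X$. If $X$ is a flat cone, this solution is exact. Otherwise $\rho_j\le C\eps(t_j)$, so $c_j\to\infty$. Then $F/c_j$ has the same limit, which is exact by \eqref{exact}. Either way, this contradicts Proposition \ref{liouALE}.

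\emph{Case 3: $\rho_j\to0$ and $\rho^2|P|(x_j,t_j)\ge c_j/2$.} Then $c_j\le C$. So $w(x_j,t_j)\to0$, and the blow-up is a flat cone. On it, $\rho_j^2G/c_j\to0$. Hence $\rho_j^2P/c_j$ converges to a nonzero closed anti-selfdual Weyl-type tensor, bounded by $C(r^{-5}+r^{-5/2})$. This contradicts Proposition \ref{liouW}.
\end{proof}

For a single ancient flow, the proposition gives the estimates for $t\ll0$ with constants independent of $\theta$. From now on we therefore take $\ell=\bar\ell=\eta=0$ in that case. We record three consequences.

First, apply \eqref{alpha} to $|\alpha|$ times a cutoff function equal to $1$ on a cap. If the heat kernel satisfies the bound $C(t'-t'')^{-2}$ on $[t-\tau,t]$, where $\tau\le1$, then Duhamel's formula gives
\begin{equation}\label{duhamel}
\|\alpha(t)\|_{L^\infty}\le C\tau^{-2/3}\sup_{[t-\tau,t]}\|w+w^2\|_{L^3}.
\end{equation}

Second, by \eqref{cover}, a minimizing geodesic spends length at most $Cs$ in $\{\rho\le s\}$. Thus (H1) alone gives
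\begin{equation}\label{distort}
|\partial_td_t(x,y)|\le CQ\big(\eps+\bar\ell\,d_t(x,y)\big).
\end{equation}

Third, suppose $\eps\le Ce^t$. By \eqref{distort} and $\rho\simeq\rt$, we have $\rho(x,t')+e^t\simeq\rho(x,t)+e^t$ for $t'\le t$. Take a chart in which $g(t')$ is close to $g_o$ in scale-invariant norms and $\rho(\cdot,t')\simeq r$. Integrating \eqref{flow} gives, for a large constant $L$,
\begin{equation}\label{world}
r^l\big|\nabla^l(g(t)-g(t'))\big|\le C\big((e^t/r)^3+\eta\,\eps_0/r\big)\qquad\text{where }r\ge Le^t.
\end{equation}

\section{The size of the bubbles}\label{sec:size}

\begin{prop}\label{size}
Let $g(t)$ come out of $M_o$ and have spin caps. For $t\ll0$,
\[
\rho\ge ce^t,\qquad|G|\le C(e^t/\rho)^3,\qquad|A-\operatorname{Id}|\le Ce^{4t/3}.
\]
Every sequence $t_j\to-\infty$ has a subsequence along which $g(t_j)$ has a profile of order $3$ at the scales $e^{t_j}$, with all derivatives.
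\end{prop}
\begin{proof}
\emph{Step 1: the hypotheses.} Put $\eps(t)^4=\sup_{t'\le t}\|G(t')\|_{L^2}^2$. Theorem \ref{hk} gives (H1), and then $\eps\to0$ by \eqref{cover}. For (H2), consider a nonflat blow-up at scales $s$. By Proposition \ref{liouALE}(a), some $\omega_i$ has a nonzero pairing with a compactly supported closed form $\beta$ on the universal cover of the regular part. By \eqref{exact}, $\int F_i\wedge\beta=O(s^3)$, while $|\int\omega_i\wedge\beta|\simeq s^2$. Hence $\|G\|_{L^2}\ge cs^2$, that is, $s\le C\eps$. This proves (H2). Applied at the minimum of $\rho$, it gives $0<m(t):=\min\rho(\cdot,t)\le C\eps(t)$.

\emph{Step 2: the largest scale.} By \eqref{cover}, $\|w+w^2\|_{L^3}\le C\eps^{4/3}$ and $\|w+w^2\|_{L^1}\le C\eps^3$. So \eqref{duhamel} and interior estimates give
\begin{equation}\label{small}
|\alpha|+\rho|\nabla A|\le C\eps^{4/3}.
\end{equation}
In particular $\|\alpha\|_{L^2}^2\le C\eps^{13/3}$. Multiplying \eqref{alpha} by $\alpha$ and integrating on each cap, with a cutoff, we also find $\int_t^{t+1}\|\nabla A\|_{L^2}^2\le C\eps(t+1)^{13/3}$.

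Let $y=\|B\|_{L^2}^2$ and $\bar y(t)=\sup_{t'\le t}y(t')$. Then $\bar y\simeq\eps^4$. Lemma \ref{weitz}, a partition of unity, and $|d_\nabla^*B|\le C|\nabla A|$ give
\[
y'=4\kappa y+O\big(\|\nabla A\|_{L^2}^2+\eps^{16/3}\big).
\]
Hence
\[
y(t+1)=\exp\Big(4\int_t^{t+1}\kappa\Big)\,y(t)+O\big(\bar y(t+1)^{13/12}\big).
\]
Since $\kappa\to1$, taking suprema gives $\bar y(t+1)=(e^4+o(1))\bar y(t)$, so $\bar y\le Ce^{3t}$. Then \eqref{alpha} gives $|\kappa-1|\le Ce^{3t}$. The recursion improves to $\bar y(t+1)=e^4(1+O(e^{t/4}))\bar y(t)$. Therefore $\eps\simeq e^t$.

\emph{Step 3: the smallest scale.} A blow-up at points with $\rho\le Cm(t)$ is a smooth hyperk\"ahler ALE space of bounded geometry. In such a space, by the monotonicity formula, the holomorphic representative of a root has area $|\zeta|\ge c$, and its diameter is controlled by its area. Compactness and Lemma \ref{frame} give constants $c,C_0,C_1$ with the following properties for $t\ll0$. Call a cycle \emph{admissible} if it represents a root in a cap and has mass at most $C_1m^2$ and diameter at most $C_1m$.
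\begin{enumerate}
\item Admissible cycles have $|\zeta|\ge cm^2$, and one of them has $|\zeta|\le C_0m^2$.
\item A cycle which represents a root, with mass $O(m^2)$, diameter $O(m)$ and $|\zeta|\le C_0m^2$, is homologous to an admissible one within a simply connected domain of bounded geometry at scale $m$.
\end{enumerate}

Start at time $t$ with an admissible cycle with $|\zeta|\le C_0m(t)^2$, and advance by time steps of length $m$. Since $|G|\le Cm^{-1/2}$, the metric changes by a factor $1+o(1)$ during a step. As $\rho\simeq\rt$, $m$ changes by a bounded factor. At the end of the step, replace the cycle using (2) if $|\zeta|\le C_0m^2$. Otherwise, use (1) to switch to an admissible cycle of smaller period.

The replacement increases $\log|\zeta|$ by at most $Cm^{3/2}$. By \eqref{period} and \eqref{small}, a whole step starting at time $t'$ therefore increases $\log|\zeta|$ by at most $(2+Ce^{t'/2})\,m(t')$. Stop in a fixed interval $[T-1,T]$, where $|\zeta|$ is bounded below. This gives $m(t)^2e^{-2t}\ge c$.

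\emph{Step 4: the profile.} Apply \eqref{world} to the charts given by the convergence to $M_o$ at times $t'\to-\infty$. For fixed $t$, these charts subconverge to an embedding $\Phi$ of $\{r\ge Le^t\}$ with $r^l|\nabla^l(\Phi^*g(t)-g_o)|\le C_l(e^t/r)^3$. By Step 3, the blow-ups at $r=Le^{t_j}$ are smooth. They are hyperk\"ahler ALE spaces, and the rescaled embeddings subconverge to charts at infinity.
\end{proof}

\section{Flows starting near a model metric}\label{sec:forward}

\begin{prop}\label{forward}
Fix a configuration $\N$. Let $t_j\to-\infty$, and let $g_j(t)$ solve \eqref{flow} on $M_\N$ with $\eta_j=\|g_j(t_j)-\gamma_{e^{t_j}}\|_{10,1}\to0$. For every sequence $\tau_j\ge t_j$ with $\tau_j\to-\infty$, the flows exist on $[t_j,\tau_j]$ for large $j$. They satisfy the hypotheses of the initial value case of Section \ref{sec:weight}, and
\[
\sup_{t\in[t_j,\tau_j]}\dd_{e^t}(g_j(t),\N)\to0.
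\]
\end{prop}
\begin{proof}
Only finitely many configurations $\N'$ have the same periods as $\N$. By Lemma \ref{ident}(b), we can fix a small $\theta>0$ such that $\liminf_{\eps\to0}\dd_\eps(\gamma_\eps(\N'),\N)>2\theta$ for those which are not equivalent to $\N$.

Use the weight $w$ with $t_0=t_j$ and $\eta=\eta_j$. The assumption at time $t_0$ holds by \eqref{model}. Let $[t_j,T_j]\subset[t_j,\tau_j]$ be the maximal interval on which
\begin{equation}\label{boot}
\dd_{e^t}(g_j(t),\N)\le\theta,\qquad|G|+\rho^2|P|\le(e^{\tau_j}+\eta_j)^{-1/2}\,w.
\end{equation}
These quantities are continuous in $t$, and the first bound controls the curvature. It suffices to show that on this interval the first quantity tends to $0$ and $Q$ stays bounded.

\emph{Step 1: weighted estimates.} The first bound in \eqref{boot} gives (H1), $\rho\ge c\eps$, $|\kappa-1|\le C\eps^{1/2}$ and a uniform Sobolev inequality. It also identifies the limits of the time slices at scales $\rho\gg\eps$. The second bound gives $\rho^2|G|\to0$. Together with \eqref{distort}, this shows that all limits are static. Those at scale $\eps$ are simply connected ALE spaces with $F=0$, hence hyperk\"ahler. So (H2) holds, and $Q\le C$ by Proposition \ref{weighted}.

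\emph{Step 2: integrable errors.} Call $[t_0,t_0+2\eps_0^{1/5}]$ the \emph{initial layer}. Let $\delta(t)=1+\bar\ell(t)$ in it, and $\delta(t)=\eps^{1/4}$ afterwards. Then $\int_{t_j}^{\tau_j}\delta\to0$. We claim that
\begin{equation}\label{errors}
|\kappa-1|+|\alpha|+(\rho/\eps)^{1/4}\rho|\nabla A|+\eps^2|F|^2\le C\delta(t).
\end{equation}
In the layer this follows from Proposition \ref{weighted}. After it, take $\tau=\min\{1,(t-t_0)/2\}\ge c\eps^{1/5}$. On $[t-\tau,t]$ we have $\ell\le\eps_0^{3/4}\rho^{-1/2}$. Hence
\begin{equation}\label{after}
|\Ric|\le C,\qquad\|w+w^2\|_{L^4}\le C\eps^{3/4},
\end{equation}
and the Sobolev inequality gives the heat kernel bound. So \eqref{duhamel} yields $|\alpha|\le C\eps^{1/2}$. Interpolation with $\rho^2|\nabla^2\alpha|\le Cw\le C(\eps/\rho)^{1/2}$ proves \eqref{errors}.

\emph{Step 3: the periods.} By \eqref{world}, in the initial chart $g_j(t)-g_o=O(\eps/r)$ on $\{r\ge L\eps\}$, with six scaled derivatives. So for any $t_j'\in[t_j,T_j]$, a subsequence of $g_j(t_j')$ has a profile $\N'$ of order $1$.

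Fix a meridian from the equator to $p_i$. At its starting point, fix a time-independent frame of $\Lambda^+$ which converges to the $g_o$-parallel transport of the standard triple at $p_i$. On each interval $[n,n+1]$ with $n\in t_j+\mathbb N$, apply Lemma \ref{frame} to the roots in the domain bounded by $\{r=Le^{n+1}\}$. Rescaled by $e^{-n}$, these domains form a precompact family. As base frame, take the $g_j(t)$-parallel transport of the fixed frame along the meridian. It rotates with speed at most $C\int|\nabla A|\,dr\le C\delta(t)$. By \eqref{period} and \eqref{errors},
\[
\Big|\frac d{dt}\big(e^{-2t}\zeta\big)\Big|\le C\delta(t).
\]
The changes of domain contribute at most $C\sum_ne^{2n}\sup|F(n)|=o(1)$. So $e^{-2t}\zeta$ changes by $o(1)$ between $t_j$ and $t_j'$. Parallel transport down to $r=L'\eps$ differs from that of $g_o$ by $O(1/L')$. Hence our frames converge to the normalized K\"ahler forms of $\N$ at time $t_j$, and to those of $\N'$ at time $t_j'$.

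Thus $\N'$ has the same periods as $\N$. By \eqref{boot}, Lemma \ref{ident} and the choice of $\theta$, the two configurations are equivalent, and $\dd_{e^{t_j'}}(g_j(t_j'),\N)\to0$.
\end{proof}

\section{The linearized flow and the proof of the main results}\label{sec:uniq}

\subsection{An $L^2$ estimate}

\begin{prop}\label{contract}
Along the flows of Proposition \ref{forward}, let $h$ be a symmetric tensor with
\begin{equation}\label{lin}
D_th=\Delta h+2\Rm(h)+c(t)g,\qquad\int\tr h=0.
\end{equation}
For large $j$, independently of $h$, we have $\|h(t)\|_{L^2}\le2e^{2(t-t_j)}\|h(t_j)\|_{L^2}$ on $[t_j,\tau_j]$.
\end{prop}
\begin{proof}
Unmarked norms are $L^2$ norms. Write $h=ug+\phi$ with $\phi$ traceless, so that $\int u=0$ and $|h|^2=4u^2+|\phi|^2$. Then
\begin{equation}\label{energy}
\frac12\frac d{dt}\|h\|^2=4\int\Big(\frac R2u^2-|\nabla u|^2\Big)+\int\langle\mathcal L\phi,\phi\rangle+4\int u\langle E,\phi\rangle-\frac12\int(R-\bar R)|h|^2.
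\end{equation}
As $\int\delta\to0$, it suffices to bound the right side by $(2+C\delta(t))\|h\|^2$.

\emph{The traceless part.} Let $\lambda$ be the top eigenvalue of $\mathcal L$, with unit eigentensor $\phi_0$. Take $\chi_1^2+\chi_2^2=1$, where each $\chi_i$ is supported in a slightly enlarged cap, and the gradients are supported in a band $U$ around the equator. Lemma \ref{weitz}, used in the orientation of each cap, and \eqref{errors} give
\begin{equation}\label{ims}
\lambda+2\sum_i\|d_\nabla^*(\chi_i\phi_0)\|^2\le2+C\delta+C\|\phi_0\|_{L^2(U)}^2.
\end{equation}
In the initial layer, $\delta\ge1$ and $|E|\le C\delta$, so \eqref{ims} already bounds \eqref{energy} as required. Consider later times, and suppose $\lambda\ge2$. Both terms on the left of \eqref{ims} are then bounded.

Identify $g$ with a metric close to the model, as in \eqref{boot}. On $M_o$, solve $(\lambda+2-\Delta_{g_o})\xi=\mathbf 1_U\phi_0$. The $H^2$ norm of $\xi$, and its $C^2$ norm near the poles, are at most $C\|\phi_0\|_{L^2(U)}$. Let $\xi'$ be its $g$-traceless part. Put $s=\eps^{1/3}$, and let $\chi$ increase from $0$ to $1$ for $r\in[s,2s]$. Expand the identity
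\[
\int\langle\phi_0,(\lambda-\mathcal L)(\chi\xi')\rangle=0.
\]
Since $\mathcal L=\Delta-2$ for $g_o$, the main term is $\|\phi_0\|_{L^2(U)}^2$. The difference $g-g_o=O((\eps/r)^{1/2})$ produces an error of at most $C(\eps/s)^{1/2}\|\phi_0\|_{L^2(U)}$. By Lemma \ref{weitz} and one integration by parts, the commutator with $\chi$ contributes at most
\[
C\Big(1+\sum_i\|d_\nabla^*(\chi_i\phi_0)\|\Big)\|\nabla\chi\|\,\|\phi_0\|_{L^2(U)}\le Cs\,\|\phi_0\|_{L^2(U)}.
\]
Hence $\|\phi_0\|_{L^2(U)}\le C\eps^{1/3}$, and \eqref{ims} gives $\lambda\le2+C\delta$.

\emph{The trace part.} Let $v$ be a first nonconstant eigenfunction of $-\Delta$, with eigenvalue $\lambda_1\le C$. By \eqref{after} and Moser iteration, $\|\nabla v\|_{L^\infty}\le C\|\nabla v\|$. Bochner's formula gives
\[
\tfrac34\lambda_1\|\nabla v\|^2\ge\int\Ric(\nabla v,\nabla v)\ge\big(3-C\|\Ric-3g\|_{L^1}\big)\|\nabla v\|^2.
\]
So $\lambda_1\ge4-C\delta$, while $R/2\le6+C\delta$. By \eqref{after} and the Sobolev inequality, the cross term in \eqref{energy} is at most $C\|E\|_{L^4}\|u\|_{L^4}\|\phi\|\le C\delta(\|\nabla u\|^2+\|\phi\|^2)$. Finally $|R-\bar R|\le C\delta$. Adding these estimates proves the claim.
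\end{proof}

In Propositions \ref{forward} and \ref{contract}, the sequence $\tau_j\to-\infty$ is arbitrary, and we may pass to subsequences. By a diagonal argument, there is therefore a \emph{fixed} $T$ such that, for large $j$, the following hold on $[t_j,T]$: the flow exists, $\dd_{e^t}(g_j(t),\N)\le\theta$, $Q\le C$, and the estimate of Proposition \ref{contract} is valid. The same argument gives uniformity over families of initial data for which $\eta_j\to0$ uniformly.

\subsection{Proof of Theorem \ref{main}}
(1) By Proposition \ref{size}, some sequence $g(t_j)$ has a profile $\N$ of order $3$. By Lemma \ref{ident}(a), Proposition \ref{forward} applies to the flow started at $t_j$. Any sequence of times tending to $-\infty$ can serve as $\tau_j$, after passing to a subsequence of $(t_j)$. So $g$ is asymptotic to $\N$. The final assertions of the theorem follow from this, from Proposition \ref{size} and from \eqref{distort}.

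(2) Start \eqref{flow} at time $t_j\to-\infty$ from $\gamma_{e^{t_j}}(\N)$. The flows have uniformly bounded geometry and diameter on compact subintervals of $(-\infty,T]$. By Hamilton's compactness theorem, they subconverge to an ancient solution on $M_\N$. It is asymptotic to $\N$ by Proposition \ref{forward}. Its Ricci curvature and its Sobolev constants are bounded, and $\bar R\to12$. So the unnormalized flow is ancient and has bounded Nash entropy. Its blow-downs converge smoothly to the shrinking $M_o^{\rm reg}$, outside sets whose volume tends to $0$. By the density bound in (B1), these sets carry no measure in the limit. So every tangent flow is $M_o$. The caps are spin because the bubbles are hyperk\"ahler.

(3) Isometric flows have equivalent configurations, by Lemma \ref{ident}(b). Conversely, let $g^0$ and $g^1$ be asymptotic to $\N$. Along a common sequence $t_j\to-\infty$, both have profiles of order $3$, which are equivalent to $\N$. By Lemma \ref{ident}(a), after applying diffeomorphisms,
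\[
\|g^i(t_j)-\gamma_{e^{t_j}}\|_{10,5/2}\to0,\qquad i=0,1.
\]
For $s\in[0,1]$, let $g_j^s(t)$ be the flow starting at time $t_j$ from $(1-s)g^0(t_j)+sg^1(t_j)$, rescaled to have the volume of $M_o$. These flows satisfy our estimates on $[t_j,T]$, uniformly in $s$. The $L^2$ norm of $(\eps/r)^{5/2}$ is $O(\eps^2)$. Hence
\[
\|\partial_sg_j^s(t_j)\|_{L^2}=o(e^{2t_j}).
\]

We now apply the linearized DeTurck trick. Solve
\[
\partial_tV=\Delta V+\Ric(V)+\operatorname{div}(\partial_sg)-\tfrac12\nabla\tr(\partial_sg),\qquad V(t_j)=0.
\]
Then $h=\partial_sg+\operatorname{Lie}_Vg$ satisfies \eqref{lin}. The trace condition holds because the volume does not depend on $s$. By Proposition \ref{contract}, $\|h\|_{L^2}\to0$ on $[T-1,T]$, uniformly in $s$. The geometry is bounded on this interval, and the trace condition gives $|c(t)|\le C\|h\|_{L^2}$ there. So $h(T)\to0$ uniformly.

Integrating the vector fields $V(T)$ in $s$ yields $(1+o(1))$-bi-Lipschitz diffeomorphisms between $g^0(T)$ and $g^1(T)$. These two metrics are therefore isometric. Forward uniqueness and backward uniqueness \cite{Kot} finish the proof.\qed

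\subsection{Proof of Corollary \ref{cor:count}}
Each bubble depends on its $3k$ periods, up to finite ambiguity. Write $\Sp^4\subset\RR^4\times\RR$, and identify both tangent cones with $\RR^4/\Gamma$.

Suppose that the two triples have the same duality on $\RR^4$. Then $M_\N$ is simply connected and spin, with signature $0$ and $b_2=2k$. By Freedman's theorem, it is homeomorphic to $\#k(\Sp^2\times\Sp^2)$. The identity component of $\operatorname{Isom}(M_o)$ acts on the periods by simultaneous rotations of $\RR^3$, with generic orbits of dimension $3$. Translation of $t$ multiplies them by a common factor. This leaves $6k-4$ parameters.

If the dualities are opposite, then $\Gamma=\ZZ_2$, and the intersection form is definite of rank $2$. Each bubble is an Eguchi--Hanson space, determined by its period up to sign. The group $\operatorname{SO}(4)$ rotates the two periods independently, and only the ratio of their lengths remains.\qed

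\subsection{Proof of Corollary \ref{cor:conj}}
(1) The spin structures on $\Sp^3/\Gamma$ are parametrized by $\operatorname{Hom}(\Gamma,\ZZ_2)$. This group is trivial for the listed groups other than $\ZZ_2$. For $\ZZ_2$, each of the two spin structures on the cone has parallel spinors, of one chirality or the other. We orient each cap accordingly.

(2) By the Mayer--Vietoris sequence, $H_1(\mathbb{RP}^3)=\ZZ_2$ surjects onto the first homology of each cap. If this map were an isomorphism, the generator of $H^1(\mathbb{RP}^3;\ZZ_2)$ would extend over the cap. This is impossible, since its cube is nonzero. So both caps have $H_1=0$, and their intersection forms have determinant $\pm2$. As $b_2(M)\le2$, both forms are $(\pm2)$. They are even, so the caps are spin, and we conclude as in (1).\qed

\begin{thebibliography}{Bam4}
\bibitem[Bam1]{Bam1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
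\bibitem[Bam2]{Bam2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).
\bibitem[Bam3]{Bam3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[Bam4]{Bam4} R. Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, arXiv:2110.02254.
\bibitem[BKN]{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem[Biq]{Biq} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).
\bibitem[BR]{BR} O. Biquard and Y. Rollin, \emph{Wormholes in ACH Einstein manifolds}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem[BK]{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).
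\bibitem[CGH]{CGH} D. Calderbank, P. Gauduchon and M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).
\bibitem[CMZ]{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{A uniform Sobolev inequality for ancient Ricci flows with bounded Nash entropy}, arXiv:2107.01419.
\bibitem[DO]{DO} A. Deruelle and T. Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075.
\bibitem[Kot]{Kot} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).
\bibitem[Kr1]{Kr1} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).
\bibitem[Kr2]{Kr2} P. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989).
\bibitem[Li]{Li} Y. Li, \emph{Parametrization of ancient Ricci flows with smooth compact tangent shrinkers}, arXiv:2610.30939.
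\bibitem[LO]{LO} I. Lopez and T. Ozuch, \emph{Ancient and expanding spin ALE Ricci flows}, arXiv:2407.18438.
\bibitem[NO]{NO} K. Naff and T. Ozuch, \emph{Linear stability and instability of K\"ahler Ricci solitons}, arXiv:2511.15885.
\bibitem[Nak]{Nak} H. Nakajima, \emph{Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem}, Adv. Stud. Pure Math. 18-I (1990).
\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[Wit]{Wit} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).
\end{thebibliography}
\end{document}
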